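\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\qbar}{\overline{\mathbb{Q}}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\td}{\mathrm{Td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\htd}{\widehat{\mathrm{Td}}}
\newcommand{\ttd}{\widetilde{\mathrm{Td}}}
\newcommand{\hch}{\widehat{\mathrm{ch}}}
\newcommand{\hdeg}{\widehat{\deg}}
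\newcommand{\hchi}{\widehat{\chi}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\cv}{\mathrm{cv}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ov}{\overline}
\numberwithin{equation}{section}

\title[Arithmetic Riemann--Roch for orbifolds]{An Arithmetic Riemann--Roch Theorem for Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an arithmetic Riemann--Roch theorem for Deligne--Mumford orbifolds of any dimension, away from the primes dividing the orders of the stabilizers. It computes the degree of the determinant of the cohomology, with its orbifold Quillen metric, on the inertia stack. The orbifold need not be the quotient of a scheme by a finite group. The proof combines a Kirillov formula for the infinitesimal equivariant analytic torsion of projective space with a tower of cyclic covers.
\end{abstract}
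\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
The arithmetic Riemann--Roch theorem of Gillet and Soul\'e \cite{GS92} computes the degree of the determinant of the cohomology of a Hermitian vector bundle on an arithmetic variety. This line carries the Quillen metric, which is the $L^2$-metric corrected by the Ray--Singer analytic torsion \cite{RS}, and the analytic core of the proof is the immersion formula of Bismut and Lebeau \cite{BL}. The theorem was extended to higher degrees in \cite{GRS}, by means of the torsion forms of Bismut and K\"ohler \cite{BK}. Fixed point formulas for actions of $\mu_n$ were obtained by K\"ohler and Roessler \cite{KR} and by Tang \cite{Tang}.

Many spaces of arithmetic interest are Deligne--Mumford stacks. Their geometric Riemann--Roch theorem, due to Kawasaki \cite{Kawasaki} and To\"en \cite{Toen}, involves the inertia stack. Several ingredients of an arithmetic version exist. Gillet \cite{Gi} constructed arithmetic Chow groups of stacks, and Ma \cite{Ma05}, \cite{Ma21} defined the orbifold Quillen metric and determined its behavior under immersions and submersions. To our knowledge, the formula itself has been available in two situations only. For the quotient of a scheme by a finite group, one can average the formula of \cite{KR}. In relative dimension one, there is the theorem of Freixas i Montplet and von Pippich \cite{FvP}, which also allows cusps. This leaves out the weighted projective stacks of higher dimension and the moduli stacks $\ov{\mathcal M}_h$ of stable curves. They are simply connected, so no scheme is a finite \'etale cover of them.

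One step of our proof uses the infinitesimal equivariant torsion $T_{g,K}$ of Bismut and Goette \cite{BG}, which Li \cite{Li} has extended to families. Here $g$ lies in a compact Lie group and $K$ in the Lie algebra of its centralizer. The comparison formulas of \cite{BG}, \cite{Li} describe the singularity of the ordinary equivariant torsion $T_{ge^K}$ at $K=0$. By contrast $T_{g,K}$ is analytic in $K$, so a curvature can be substituted for $K$. A guiding principle of \cite{Li} is that the result of this substitution is the equivariant torsion form of the associated fibration. This fits the inertia stack, where every vector bundle carries both an automorphism $g$ and a curvature commuting with $g$. At the level of indices, Vergne \cite{V} obtained orbifold formulas from Kirillov formulas in this way.

The purpose of this article is to prove the arithmetic Riemann--Roch theorem for orbifolds in all dimensions.

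The main difficulty is that the proof of \cite{GS92} begins by embedding the variety in a projective space, and an orbifold has no such embedding. We instead connect the orbifold to a finite quotient of a scheme by a chain of projective bundles and divisors, and we show that the error in the formula is preserved along the chain. Ma's immersion formula takes care of the divisors. For the projective bundles one needs an arithmetic identity for the torsion form on every component of the inertia stack, and we express it through the infinitesimal torsion.

We now state the results. Let $N\geq 1$, and put
\begin{equation}
S=\Spec\zz[1/N],\qquad \Lambda_N=\sum_{p\mid N}\qbar\log p\subset\cc .
\end{equation}
An \emph{arithmetic orbifold} is a regular Deligne--Mumford stack $\X$, proper over $S$, with projective coarse space and trivial generic stabilizers, which satisfies the following.

\textbf{Assumption (*)}: The orders of the stabilizers are invertible on $S$. The inertia stack of $\X$, and so $\X$ itself, is flat over $S$. There is a vector bundle on $\X$ on which all stabilizers act faithfully.

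If $\X$ is smooth over $S$, the first condition implies the other two, with the tangent bundle as faithful bundle. Bad reduction is allowed, and a stack over a localized ring of integers is regarded as a stack over $S$.

Let $X=\X(\cc)$, equipped with an orbifold K\"ahler metric, and let $\ov E$ be a Hermitian vector bundle on $\X$. All metrics are assumed invariant under complex conjugation. Let $\hchi(\X,\ov E)$ be the arithmetic degree of $\det R\Gamma(\X,E)$ with its Quillen metric. Let $I\X$ be the inertia stack, let $IX$ be its complex orbifold, and let $g$ be the tautological automorphism on it. In Section \ref{s1} we define the classes $\hch_g(\ov E)$ and $\htd_g(\X)$ on $I\X$, their degree $\hdeg_{I\X}$, and Bismut's equivariant $R$-genus $R_g$.

\begin{theorem}\label{main}
For every arithmetic orbifold $\X$ and every Hermitian vector bundle $\ov E$ on $\X$, the following identity holds in $\cc/\Lambda_N$,
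\begin{multline}\label{maineq}
\hchi(\X,\ov E)=\hdeg_{I\X}\Big(\htd_g(\X)\,\hch_g(\ov E)\Big)\\
-\frac12\int_{IX}\td_g(TX)R_g(TX)\ch_g(E).
\end{multline}
\end{theorem}

For a scheme, one can take $N=1$, and \eqref{maineq} is the formula of \cite{GS92}. Theorem \ref{main} applies to the weighted projective stacks with coprime weights and to $\ov{\mathcal M}_h$ for $h\geq3$, for suitable $N$. It concerns the determinant of the cohomology over $S$. We do not treat higher dimensional bases, or the primes that divide the order of a stabilizer.

The identity needed for projective bundles is as follows. Let $\zeta=e^{2i\pi/n}$. Let $\ov V=\bigoplus_{j\in\zz/n}\ov V_j$ be an orthogonally graded Hermitian bundle of rank $r$, on which $g$ acts by $\zeta^j$ in degree $j$, and let $R^V$ be its curvature. Let $\pi$ be the projection of the bundle $\pp(V)$ of lines in $V$, with relative tangent bundle $T_\pi$ carrying the Fubini--Study metric. For $k\geq0$, let $\ov F_k$ be $\pi_*\OO(k)=\mathrm{Sym}^kV^*$ with its $L^2$-metric. Put
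\begin{equation}\label{theta}
\Theta(\ov V)=\hch_g(\ov F_k)-\pi_*\Big(\htd_g(\ov T_\pi)\big(1-a(R_g(T_\pi))\big)\hch_g(\ov{\OO}(k))\Big).
\end{equation}
Here $\pi_*$ is taken along the fixed locus $\coprod_j\pp(V_j)$, and $a$ is the usual map from forms to arithmetic classes. Let $T_{g,K}$ be the infinitesimal equivariant torsion of $(\pp^{r-1}(\cc),\OO(k))$.

\begin{theorem}\label{kir}
For every graded Hermitian bundle $\ov V$ on a regular Deligne--Mumford stack which is proper over $S$ and has a projective coarse space,
\begin{equation}\label{kireq}
\Theta(\ov V)=a\big(T_{g,K}\big)\qquad\text{for }K=\frac{i}{2\pi}R^V .
\end{equation}
\end{theorem}

Theorem \ref{kir} is a Kirillov form of the Lefschetz formula of \cite{KR} for projective space. We pass from the Lefschetz form to the Kirillov form through associated fibrations, so we never have to evaluate the currents in the comparison formula. Over a scheme, and written with torsion forms, \eqref{kireq} can also be extracted from \cite{Tang} and \cite{GRS}.

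When the singularities are isolated, the contribution of the $R$-genus is explicit. Let $n$ be the least common multiple of the orders of the stabilizers, and write $G_x$ for the stabilizer of $x\in X$.

\begin{corollary}\label{cor}
Suppose that only finitely many points of $X$ have a nontrivial stabilizer. Then, modulo $\Lambda_N$, the integral in \eqref{maineq} is the sum of $\int_X\td(TX)R(TX)\ch(E)$ and of
\begin{equation}
\sum_{x}\frac1{|G_x|}\sum_{g\in G_x\setminus\{1\}}\frac{\Tr[g|_{E_x}]}{\det(1-g^{-1}|_{T_xX})}
\sum_{k=1}^{n-1}\Tr\big[(g^k-g^{-k})|_{T_xX}\big]\log\Gamma\Big(\frac kn\Big).
\end{equation}
\end{corollary}

The plan of the paper is the following. In Section \ref{s1}, we set up arithmetic characteristic classes on stacks. In Section \ref{s2}, we state the results of Ma and of K\"ohler--Roessler that we use. In Section \ref{s3}, we recall the infinitesimal torsion and prove Theorem \ref{kir}. In Section \ref{s4}, we prove Theorem \ref{main} and Corollary \ref{cor}, assuming an intermediate result on the branch divisors of our cyclic covers. That result is established in Section \ref{s5}.

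\section{Arithmetic Characteristic Classes on Orbifolds}\label{s1}
This section defines the right-hand side of \eqref{maineq}. In Section \ref{s11}, we fix our conventions on schemes. In Section \ref{s12}, we define arithmetic degrees on a stack by pulling back to schemes. In Section \ref{s13}, we introduce the classes on the inertia stack.

\subsection{Arithmetic Chow rings}\label{s11}
Let $Z$ be a regular scheme, projective over $S$ and not necessarily flat. Let $\widetilde A(Z)$ be the space of sums of complex $(p,p)$-forms on $Z(\cc)$, modulo the images of $\partial$ and $\ov\partial$. Let $\hC(Z)$ be the arithmetic Chow ring of \cite{GS90a}, with cycles having coefficients in $\qbar$ and with complex forms. Precisely, it is the quotient of $(\widehat{CH}(Z)\otimes\qbar)\oplus\widetilde A(Z)$ that identifies $a(\eta)\otimes c$ with $c\eta$. We have an exact sequence
\begin{equation}\label{exact}
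\widetilde A(Z)\overset{a}{\longrightarrow}\hC(Z)\longrightarrow CH(Z)\otimes\qbar\longrightarrow0 .
\end{equation}
Let $\cv(x)$ be the curvature form of $x\in\hC(Z)$, and let $\hdeg:\hC(Z)\to\cc/\Lambda_N$ be the degree of the component of top codimension. With $dd^c=\ov\partial\partial/2i\pi$,
\begin{equation}\label{rules}
\cv(a(\eta))=dd^c\eta,\qquad x\,a(\eta)=a(\cv(x)\eta),\qquad \hdeg\,a(\eta)=\frac12\int_{Z(\cc)}\eta .
\end{equation}
Let $\phi$ be a characteristic class, and let $\mathscr E:0\to E'\to E\to E''\to0$ be an exact sequence of bundles with metrics. We normalize the Bott--Chern class as in \cite{GS90b}, so that
\begin{equation}\label{bc}
\widehat\phi(\ov E{}'\oplus\ov E{}'')-\widehat\phi(\ov E)=a(\widetilde\phi(\mathscr E)).
\end{equation}

\subsection{Arithmetic degrees on stacks}\label{s12}
Let $W$ be a regular Deligne--Mumford stack, proper over $S$, with projective coarse space. An element $x\in\hC(W)$ assigns to each morphism $u:Z\to W$, with $Z$ as in Section \ref{s11}, a class $u^*x\in\hC(Z)$. We require that these classes be compatible with pull-backs, and that their curvatures be the pull-backs of a smooth form $\cv(x)$ on the orbifold $W(\cc)$. Hermitian bundles on $W$ have characteristic classes in the ring $\hC(W)$, and a form $\eta$ on $W(\cc)$ gives a class $a(\eta)$.

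Every integral closed substack of $W$ has a finite cover by a scheme \cite[Th\'eor\`eme 16.6]{LMB}, and this scheme is projective. By \cite[Theorems 4.1 and 8.2]{dJ}, the substack is then the image of a generically finite morphism from an integral regular projective scheme. We call such a morphism a \emph{regular alteration}.

\begin{definition}
If $W$ is connected and $u:Z\to W$ is a regular alteration, set
\begin{equation}
\hdeg_W(x)=\frac{1}{\deg u}\,\hdeg(u^*x).
\end{equation}
In general, we sum over the components of $W$.
\end{definition}

Two regular alterations are dominated by a third one, so by the projection formula the definition does not depend on $u$. The formulas \eqref{rules} and \eqref{bc} hold on $W$. Here and below, an integral over a chart $[U/G]$ means $|G|^{-1}$ times the integral over $U$, even when $G$ does not act effectively.

\begin{lemma}\label{divlemma}
Let $s$ be a section of a Hermitian line bundle $\ov L$ on $W$, whose zero locus is a regular divisor $W'$. For $x\in\hC(W)$,
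\begin{equation}\label{diveq}
\hdeg_W\big(x\,\widehat c_1(\ov L)\big)=\hdeg_{W'}(x)-\frac12\int_{W(\cc)}\log|s|^2\,\cv(x).
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $W$ is connected and that $x$ has codimension $\dim W-1$. Let $u:Z\to W$ be a regular alteration. By \cite[Proposition 2.3.1]{BoGS}, the analogue of \eqref{diveq} holds on $Z$, the first term on the right being the degree $\hdeg(u^*x\,|\,\mathrm{div}\,u^*s)$ of $u^*x$ on a cycle. By the same proposition, the degree on an integral subscheme $C\subset Z$ can be computed on a regular alteration of $C$.

Let $C$ be a component of $\mathrm{div}\,u^*s$. If $C$ dominates a component $W''$ of $W'$, then $\hdeg(u^*x|C)=\deg(C/W'')\,\hdeg_{W''}(x)$. Otherwise $\dim u(C)<\dim C$. Choose a regular alteration $Z'\to u(C)$, and a regular alteration $C'\to C$ whose map to $u(C)$ factors through $Z'$. The pull-back of $x$ to $Z'$ vanishes for reasons of dimension, so $\hdeg(u^*x|C)=0$. Since $u_*\mathrm{div}\,u^*s=(\deg u)[W']$, we obtain \eqref{diveq}.
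\end{proof}

We also need direct images along a projective bundle $\pi:\pp(V)\to W$, where $\ov V$ has rank $r$. We use them only for polynomials in $\xi=\widehat c_1(\ov\OO(1))$, in classes from $W$, and in classes $a(\eta)$. By the Euler sequence and \eqref{bc}, the characteristic classes of $\ov T_\pi$ are of this form, and $\xi^r$ is a combination of lower powers of $\xi$ and of a class $a(\eta)$. Moreover $\pi_*\xi^j=0$ for $j<r-1$, $\pi_*\xi^{r-1}=1$, and $\pi_*a(\eta)=a(\pi_*\eta)$. So on these classes $\pi_*$ commutes with arbitrary base change, and takes values in $\hC(W)$. A regular alteration of $W$ induces one of $\pp(V)$ of the same degree. Hence
\begin{equation}\label{proj}
\hdeg_{\pp(V)}(\pi^*x\cdot y)=\hdeg_W(x\cdot\pi_*y).
\end{equation}

\subsection{Classes on the inertia stack}\label{s13}
Let $\X$ be an arithmetic orbifold. Fix an integer $n$, invertible on $S$, which is divisible by the order of every element of every stabilizer. We take as inertia stack the stack $I\X$ of pairs $(x,\rho)$, where $\rho:\mu_n\to\mathrm{Aut}(x)$ is a homomorphism. It is finite over $\X$. \'Etale locally it is a disjoint union of fixed schemes of actions of $\mu_n$ on regular schemes, so it is regular. Setting $g=\rho(\zeta)$, with $\zeta=e^{2i\pi/n}$, identifies $I\X(\cc)$ with the usual inertia orbifold $IX$. None of the constructions below changes when $n$ is replaced by a multiple.

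The pull-back to $I\X$ of a Hermitian bundle $\ov E$ splits orthogonally into weight spaces $\ov E_j$, $j\in\zz/n$, and $g$ acts on $E_j$ by $\zeta^j$. In terms of the Chern roots $x_{j,\alpha}$ of $E_j$, set
\begin{equation}
\begin{split}
&\ch_g(E)=\sum_{j,\alpha}\zeta^je^{x_{j,\alpha}},\qquad R_g(E)=\sum_{j,\alpha}R(\zeta^j,x_{j,\alpha}),\\
&\td_g(E)=\prod_\alpha\frac{x_{0,\alpha}}{1-e^{-x_{0,\alpha}}}\prod_{j\neq0,\,\alpha}\frac1{1-\zeta^{-j}e^{-x_{j,\alpha}}}.
\end{split}
\end{equation}
Here $R(z,x)=\widetilde R(z,x)-\widetilde R(z^{-1},-x)$, where
\begin{equation}\label{Rdef}
\widetilde R(z,x)=\sum_{m\geq0}\Big(\frac{\partial L}{\partial s}(z,-m)+L(z,-m)\sum_{l=1}^m\frac1{2l}\Big)\frac{x^m}{m!}
\end{equation}
and $L(z,s)$ is the analytic continuation of $\sum_{l\geq1}z^ll^{-s}$ (cf.\ \cite{B95}, \cite{KR}). The series $\ch_g$ and $\td_g$ have algebraic coefficients, so they define classes $\hch_g(\ov E)$ and $\htd_g(\ov E)$ in $\hC(I\X)$.

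By Assumption (*) and \cite{OS}, every coherent sheaf on $\X$ is a quotient of a vector bundle. So the tangent complex of the local complete intersection morphism $\X\to S$ is represented by a complex of vector bundles $T^0\to T^1$. On $X$, we have an exact sequence $\mathscr T:0\to TX\to T^0\to T^1\to0$. Choose metrics on $T^0$ and $T^1$, and set
\begin{equation}
\begin{split}
&\htd_g(\X)=\big(\htd_g(\ov T{}^0)+a(\ttd_g(\mathscr T))\big)\,\htd_g(\ov T{}^1)^{-1},\\
&\htd{}^A_g(\X)=\htd_g(\X)\big(1-a(R_g(TX))\big).
\end{split}
\end{equation}
This is the construction of \cite[\S2.6]{GS92}, applied in each weight. As there, $\htd_g(\X)$ depends only on the metric of $TX$, and \eqref{bc} holds for distinguished triangles of tangent complexes, with the Bott--Chern class of the associated exact sequence over $\cc$.

\section{Quillen Metrics on Orbifolds}\label{s2}
This section collects the known results on which the proof rests. In Section \ref{s21}, we recall the Quillen metric and define the error term of \eqref{maineq}. In Section \ref{s22}, we state Ma's formulas. In Section \ref{s23}, we state the fixed point formula of K\"ohler and Roessler.

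\subsection{The defect}\label{s21}
We normalize $L^2$-metrics as in \cite{BL}, \cite{Li}, with the factor $(2\pi)^{-\dim X}$. Let $\zeta_q(s)$ be the zeta function of the nonzero eigenvalues of $\ov\partial\,\ov\partial{}^*+\ov\partial{}^*\ov\partial$ on orbifold $(0,q)$-forms with values in $E$. It is holomorphic at $0$ \cite{Ma05}. The analytic torsion is $T(X,\ov E)=\sum_q(-1)^{q+1}q\,\zeta_q'(0)$, and the degree for the Quillen metric is
\begin{equation}
\hchi(\X,\ov E)=\hdeg\big(\det R\Gamma(\X,E),\|\cdot\|_{L^2}\big)-\tfrac12\,T(X,\ov E).
\end{equation}

\begin{definition}
The defect of $(\X,\ov E)$ is
\begin{equation}\label{defect}
\delta(\X,E)=\hchi(\X,\ov E)-\hdeg_{I\X}\big(\htd{}^A_g(\X)\,\hch_g(\ov E)\big)\in\cc/\Lambda_N .
\end{equation}
\end{definition}
By \eqref{rules}, Theorem \ref{main} asserts that $\delta(\X,E)=0$.

\subsection{Anomaly, immersion and submersion formulas}\label{s22}
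Let $P\to B$ be a K\"ahler fibration with closed $(1,1)$-form $\omega$, on which $g$ acts fiberwise, and let $\ov F$ be an equivariant Hermitian bundle without higher direct images. We denote by $T_g(\omega,\ov F)$ the equivariant torsion form of \cite{Ma00}. It satisfies
\begin{equation}\label{transg}
dd^c\,T_g(\omega,\ov F)=\ch_g(\ov{\pi_*F})-\pi_*\big(\td_g(\ov T_\pi)\ch_g(\ov F)\big).
\end{equation}
Its construction is local on $B$ and commutes with base change. So a projective bundle over $X$ has a torsion form on $IX$.

The canonical isomorphisms of determinant lines that occur below are defined over $S$. We can therefore state the formulas for their Quillen norms in terms of $\hchi$.

\begin{theorem}[Ma]\label{Ma}
Let $\X$ be an arithmetic orbifold.

1) Suppose that the metrics on $TX$ and $E$ are changed, and let $\beta$ be the Bott--Chern class for which $dd^c\beta$ is the resulting change of $\td_g(TX)\ch_g(E)$. Then $\hchi(\X,\ov E)$ changes by $\frac12\int_{IX}\beta$.

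2) Let $s$ be a section of a line bundle $L$, whose zero locus is a divisor $\Y$ which is an arithmetic orbifold. Give $Y$ the induced metric, and choose the metric on $L$ so that $L|_Y$ has the quotient metric in $\mathscr N:0\to TY\to TX|_Y\to L|_Y\to0$. Let $I^0X$ be the part of $IX$ where $g$ acts trivially on $L$. Then
\begin{equation}\label{imm}
\begin{split}
&\hchi(\X,\ov E)-\hchi(\X,\ov E\otimes\ov L{}^{-1})-\hchi(\Y,\ov E)\\
&\quad=-\frac12\int_{I^0X}\log|s|^2\,\td_g(TX)\td_g(L)^{-1}\ch_g(E)\\
&\qquad-\frac12\int_{IY}\Big(\ttd_g(\mathscr N)\td_g(L)^{-1}+\td_g(TY)R_g(L)\Big)\ch_g(E).
\end{split}
\end{equation}

3) Let $\pi:\PP=\pp(V)\to\X$ be a projective bundle, let $\omega^P$ be a K\"ahler form on $P=\PP(\cc)$, and let $\mathscr S$ be the sequence $0\to T_\pi\to TP\to\pi^*TX\to0$. For $k\geq0$,
\begin{equation}\label{sub}
\begin{split}
&\hchi(\PP,\pi^*\ov E(k))-\hchi(\X,\ov E\otimes\ov F_k)\\
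&\quad=-\frac12\int_{IX}\td_g(TX)\ch_g(E)\,T_g(\omega^P,\ov\OO(k))-\frac12\int_{IP}\ttd_g(\mathscr S)\ch_g(\pi^*E(k)).
\end{split}
\end{equation}
\end{theorem}

Part 1) is the anomaly formula of \cite{Ma05}. Part 2) is the immersion formula of \cite{Ma05}, which has the integrands of \cite{B95}, for the resolution $E\otimes L^{-1}\to E$ of $E|_Y$. On $I^0X$, the Bott--Chern current of this complex is $\log|s|^2\,\td(L)^{-1}\ch_g(E)$ modulo $\partial$- and $\ov\partial$-exact currents \cite[\S3]{BGS90}. On the other components $s$ vanishes identically, and the current is zero. Part 3) is the submersion formula of \cite{Ma21}, the orbifold version of \cite{BB}. These references use the inverse of our determinant line, and their classes $\ttd$ have the sign opposite to \eqref{bc}.

\subsection{The fixed point formula}\label{s23}
Here $n$ need not be invertible on $S$. Let $Z$ be a regular scheme, flat and projective over $S$, with an action of $\mu_n$ and an equivariant ample line bundle. Assume that the fixed scheme $Z^{\mu_n}$ is flat over $S$. Let $\ov E$ be an equivariant Hermitian bundle, let $Z(\cc)$ carry an invariant K\"ahler metric, and let $g$ be the action of $\zeta$. Let $T_g(Z(\cc),\ov E)$ be the equivariant torsion, and set
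\begin{equation}
\hchi_g(Z,\ov E)=\sum_{j\in\zz/n}\zeta^j\,\hdeg\big(\det R\Gamma(Z,E)_j,\|\cdot\|_{L^2}\big)-\tfrac12\,T_g(Z(\cc),\ov E).
\end{equation}
Define $\delta_g(Z,E)$ by \eqref{defect}, with $\hchi_g$ in place of $\hchi$ and $Z^{\mu_n}$ in place of $I\X$.

\begin{theorem}[K\"ohler--Roessler]\label{KRthm}
We have $\delta_g(Z,E)=0$ in $\cc/\Lambda_N$.
\end{theorem}

This is \cite[Theorem 4.4]{KR} for the arithmetic ring $\zz[1/N]$ and coefficients in $\qq(\zeta)$, combined with \cite{GS92} as in \cite[Theorem 7.14]{KR}.

Formula \eqref{sub} also holds for an equivariant projective bundle over $Z$, with $\hchi_g$ in place of $\hchi$ and the fixed loci in place of the inertia orbifolds. This is the main theorem of \cite{Ma00}.

\section{An Arithmetic Kirillov Formula}\label{s3}
The goal of this section is Theorem \ref{kir}. In Section \ref{s31}, we express the torsion forms of a projective bundle through the infinitesimal torsion, following \cite[\S2.5]{BG} and \cite[\S2.2]{Li}. In Section \ref{s32}, we compute how the defect changes in a projective bundle. In Section \ref{s33}, we prove the theorem.

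\subsection{Infinitesimal torsion and torsion forms}\label{s31}
Fix $k\geq0$ and the ranks $r_j$ of the bundles $V_j$. Let $g\in U(r)$ act by $\zeta^j$ on $\cc^{r_j}$, and let $H=\prod_jU(r_j)$ be its centralizer, with Lie algebra $\mathfrak h$. The group $H$ acts on $\pp^{r-1}(\cc)$ and on $\OO(1)$, and the second action determines a moment map $\mu$ for the Fubini--Study form.

Let $D=\ov\partial+\ov\partial{}^*$ act on $\Omega^{0,\bullet}(\pp^{r-1}(\cc),\OO(k))$, and let $\mathsf N$ be the number operator. For $K\in\mathfrak h\otimes\cc$, let $\mathcal L_K$ be the Lie derivative and $c(K)$ the Clifford multiplication by the associated vector field, with the conventions of \cite{Li}. For $u>0$, put
\begin{equation}\label{gamma}
\gamma_{g,K}(u)=\Tr_{\mathrm s}\Big[g\Big(\mathsf N-i\frac{\langle\mu,K\rangle}u\Big)\exp\Big(-\mathcal L_K-\Big(\sqrt uD+\frac{c(K)}{2\sqrt{2u}}\Big)^2\Big)\Big].
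\end{equation}
For $K$ in a complex neighborhood of $0$, and uniformly in $K$, the function $\gamma_{g,K}(u)$ has an expansion $C_{-1}/u+C_0+\mathcal O(u)$ as $u\to0$, and it is $\mathcal O(u^{-\varepsilon})$ as $u\to\infty$ for some $\varepsilon>0$ (see \cite{BG}, \cite[\S2.3]{Li}). The infinitesimal torsion is
\begin{equation}\label{TgK}
T_{g,K}=-\frac{\partial}{\partial s}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^\infty u^{s-1}\gamma_{g,K}(u)\,du,
\end{equation}
where the integrals over $]0,1]$ and $[1,\infty[$ are continued separately. It is an $H$-invariant holomorphic function of $K$ near $0$.

Let $\ov V$ be a graded holomorphic Hermitian bundle with ranks $r_j$ on a complex orbifold. Let $\omega^V$ be the multiple of the curvature of $\ov\OO(1)$ on $\pp(V)$ that restricts to the Fubini--Study form on the fibers.

\begin{proposition}\label{CW}
We have the identity of differential forms
\begin{equation}\label{CWeq}
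T_g(\omega^V,\ov\OO(k))=T_{g,K}\qquad\text{for }K=\frac i{2\pi}R^V .
\end{equation}
If $\alpha$ is a real closed $(1,1)$-form on the base, then $T_g(\omega^V+\pi^*\alpha,\ov\OO(k))$ differs from this form by an exact form.
\end{proposition}
\begin{proof}
The identity \eqref{CWeq} can be checked in a chart. The fibration $\pp(V)$ is associated to the $H$-bundle of graded unitary frames, whose Chern connection has curvature $R^V$. The element $g$ is central in $H$, and so acts fiberwise. By \cite[\S2.5]{BG} and \cite[\S\S2.2--2.3]{Li}, the curvature of the Bismut superconnection and the number operator of this fibration are obtained from the two operators in \eqref{gamma} by setting $K=-R^V$. So the supertrace defining the torsion form is obtained by substituting $-R^V$ in the Taylor series of $\gamma_{g,K}(u)$. The normalization of $(p,p)$-forms by $(2i\pi)^{-p}$ turns $-R^V$ into $\frac i{2\pi}R^V$. By Cauchy's formula, the estimates for $\gamma_{g,K}(u)$ hold for each Taylor coefficient. Therefore the substitution commutes with \eqref{TgK}, which gives \eqref{CWeq}.

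For the second statement, we argue as in \cite[\S2.3]{Li} for a change of moment map. Adding $\pi^*\alpha$ does not change the superconnection. It adds to the supertrace a constant multiple of $u^{-1}\alpha\wedge\sigma_u$, where $\sigma_u$ is the equivariant Chern character form of the superconnection. The form $\sigma_u$ is closed, and its cohomology class does not depend on $u$. The continuations of $\int_0^1u^{s-2}du$ and $\int_1^\infty u^{s-2}du$ add up to zero. So the torsion form changes by a closed form whose class vanishes.
\end{proof}

We write $T(\ov V)$ for the form in \eqref{CWeq}. It is a Chern--Weil form of $\ov V$, given by one invariant power series for all bases.

\subsection{The defect of a projective bundle}\label{s32}
Let $\X$ be an arithmetic orbifold, let $\ov V$ be a Hermitian bundle on $\X$, and let $\PP=\pp(V)$. Then $I\PP=\coprod_j\pp(V_j)$ over $I\X$, and $\PP$ is an arithmetic orbifold. We give $P$ the K\"ahler form $\omega^P=\omega^V+t\pi^*\omega^X$, where $\omega^X$ is the K\"ahler form of $X$ and $t$ is large.

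\begin{proposition}\label{reldef}
We have
\begin{multline}\label{reldefeq}
\delta(\PP,\pi^*E(k))-\delta(\X,E\otimes F_k)\\
=\hdeg_{I\X}\Big(\htd{}^A_g(\X)\,\hch_g(\ov E)\big(\Theta(\ov V)-a(T(\ov V))\big)\Big).
\end{multline}
The same identity holds for $\delta_g$ in the setting of Section \ref{s23}.
\end{proposition}
\begin{proof}
By \eqref{bc},
\begin{equation*}
\htd_g(\PP)=\htd_g(\ov T_\pi)\,\pi^*\htd_g(\X)-a(\ttd_g(\mathscr S)).
\end{equation*}
The class $R_g$ is additive. Its forms are closed, so $a(R_g)a(\eta)=0$ for every $\eta$. Using \eqref{proj} and \eqref{theta}, we get
\begin{equation}\label{arsub}
\begin{split}
&\hdeg_{I\PP}\big(\htd{}^A_g(\PP)\hch_g(\pi^*\ov E(k))\big)-\hdeg_{I\X}\big(\htd{}^A_g(\X)\hch_g(\ov E\otimes\ov F_k)\big)\\
&\quad=-\hdeg_{I\X}\big(\htd{}^A_g(\X)\hch_g(\ov E)\Theta(\ov V)\big)-\frac12\int_{IP}\ttd_g(\mathscr S)\ch_g(\pi^*E(k)).
\end{split}
\end{equation}
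In \eqref{sub}, the torsion form is integrated against a closed form. By Proposition \ref{CW}, we may replace it by $T(\ov V)$. Subtracting \eqref{arsub} from \eqref{sub} gives \eqref{reldefeq}. For $\delta_g$, we use the equivariant form of \eqref{sub} in the same computation.
\end{proof}

\subsection{A proof of Theorem \ref{kir}}\label{s33}
Both sides of \eqref{kireq} commute with pull-backs. By the definition of $\hC(W)$, we may assume that the base is a regular projective scheme $Z$ over $S$.

\textbf{1. Exact sequences.} Since $T(\ov V)$ is a Chern--Weil form, $dd^cT(\ov V)=0$. By \eqref{transg} and \eqref{CWeq}, this means that
\begin{equation}\label{cv0}
\cv(\Theta(\ov V))=0 .
\end{equation}
Let $0\to V'\to V\to V''\to0$ be an exact sequence of graded bundles, with arbitrary graded metrics. There is a graded Hermitian bundle on $Z\times\pp^1$ which restricts to $\ov V$ over $0$ and to $\ov V{}'\oplus\ov V{}''$ over $\infty$ (cf.\ \cite[\S1.2]{GS90b}). For $x\in\hC(Z\times\pp^1)$, by \cite[Theorem 4.4.6]{GS90a},
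\begin{equation}
x|_{Z\times0}-x|_{Z\times\infty}=a\Big(\int_{\pp^1(\cc)}\cv(x)\log|z|^2\Big).
\end{equation}
Applying \eqref{cv0} on $Z\times\pp^1$, we find that $\Theta(\ov V)=\Theta(\ov V{}'\oplus\ov V{}'')$. The class $a(T(\ov V))$ has the same property, because a Chern--Weil form changes by a $dd^c$-exact form. Taking $V''=0$, we see that neither side of \eqref{kireq} depends on the metric.

\textbf{2. Reduction to a product of projective spaces.} Pull-back to a projective bundle is injective on $\hC(Z)$, since $\pi_*(\xi^{r-1}\pi^*x)=x$. We pull back to the flag bundles of the $V_j$. By the first step, we may then assume that $V$ is a sum of homogeneous line bundles. Each of them is the ratio of two very ample line bundles. So $V$ is the pull-back of a graded sum of line bundles on a product $B$ of projective spaces over $\zz$. It remains to prove \eqref{kireq} on $B$, with $N=1$.

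\textbf{3. The identity on $B$.} The cycle map $CH(B)\otimes\qbar\to H^\bullet(B(\cc),\cc)$ is injective. By \eqref{exact} and \eqref{cv0}, there is $\eta\in\widetilde A(B)$ such that
\begin{equation}
\Theta(\ov V)-a(T(\ov V))=a(\eta),\qquad dd^c\eta=0 .
\end{equation}
By the $\partial\ov\partial$-lemma, we may take $\eta$ closed.

Let $\mu_n$ act trivially on $B$, and on $V$ through the grading. The schemes $B$ and $\pp(V)$ are smooth over $\zz$, and so are their fixed schemes. By Theorem \ref{KRthm}, their defects $\delta_g$ vanish in $\cc/\Lambda_1=\cc$. Proposition \ref{reldef} and \eqref{rules} give
\begin{equation}
\int_{B(\cc)}\td(TB)\,\ch(E)\,\eta=0
\end{equation}
for every vector bundle $E$ on $B$. The classes $\td(TB)\ch(E)$ span $H^\bullet(B(\cc),\cc)$. By Poincar\'e duality $\eta$ is exact, so $a(\eta)=0$. This proves Theorem \ref{kir}.\qed

\section{A proof of Theorem \ref{main}}\label{s4}
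We now show that the defect vanishes. In Section \ref{s41}, we establish its formal properties. In Section \ref{s42}, we compute it for a cyclic cover. In Section \ref{s43}, we state the intermediate result that supplies enough cyclic covers. In Section \ref{s44}, we complete the proof of Theorem \ref{main}, and in Section \ref{s45} we deduce Corollary \ref{cor}.

\subsection{Properties of the defect}\label{s41}
By part 1) of Theorem \ref{Ma} and \eqref{bc}, $\delta(\X,E)$ does not depend on the metrics. Using orthogonal sums, we see that
\begin{equation}\label{add}
\delta(\X,E\oplus E')=\delta(\X,E)+\delta(\X,E').
\end{equation}
By Proposition \ref{reldef} and Theorem \ref{kir}, applied on $I\X$, for $k\geq0$,
\begin{equation}\label{dproj}
\delta(\pp(V),\pi^*E(k))=\delta(\X,E\otimes\mathrm{Sym}^kV^*).
\end{equation}

\begin{proposition}\label{ddiv}
In the situation of part 2) of Theorem \ref{Ma},
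\begin{equation}
\delta(\Y,E)=\delta(\X,E)-\delta(\X,E\otimes L^{-1}).
\end{equation}
\end{proposition}
\begin{proof}
We have $I\Y=I\X\times_\X\Y$. Let $W$ be a component of $I\X$.

If $L$ has nonzero weight on $W$, then $s$ vanishes on $W$, so $W\subset I\Y$. In this case $1-\hch_g(\ov L{}^{-1})=\htd_g(\ov L)^{-1}$ on $W$.

If $L$ has weight zero on $W$, then at a point of $W\cap I\Y$ the section $s$ is a regular parameter of weight zero, while $W$ is cut out by regular parameters of nonzero weight. So $s$ cuts out a regular divisor on $W$. In this case $1-\hch_g(\ov L{}^{-1})=\widehat c_1(\ov L)\,\htd_g(\ov L)^{-1}$ on $W$, and Lemma \ref{divlemma} applies.

Summing over the components, we obtain
\begin{equation}\label{arimm}
\begin{split}
&\hdeg_{I\X}\Big(\htd{}^A_g(\X)\hch_g(\ov E)\big(1-\hch_g(\ov L{}^{-1})\big)\Big)\\
&\quad=\hdeg_{I\Y}\Big(\htd{}^A_g(\X)\htd_g(\ov L)^{-1}\hch_g(\ov E)\Big)\\
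&\qquad-\frac12\int_{I^0X}\log|s|^2\,\td_g(TX)\td_g(L)^{-1}\ch_g(E).
\end{split}
\end{equation}
By \eqref{bc} and the additivity of $R_g$, on $I\Y$,
\begin{equation}\label{arimm2}
\htd{}^A_g(\X)\htd_g(\ov L)^{-1}=\htd{}^A_g(\Y)-a\Big(\ttd_g(\mathscr N)\td_g(L)^{-1}+\td_g(TY)R_g(L)\Big).
\end{equation}
We insert \eqref{arimm2} in \eqref{arimm} and subtract the result from \eqref{imm}. All the integrals cancel, which proves the proposition.
\end{proof}

\begin{proposition}\label{dquot}
Let $G=\mu_n^m$, with $n$ invertible on $S$. If an arithmetic orbifold is of the form $[Z/G]$ for a scheme $Z$, then $\delta([Z/G],E)=0$ for every $E$.
\end{proposition}
\begin{proof}
The scheme $Z$ is regular and finite over the coarse space, so it has a $G$-equivariant ample line bundle. Each $\rho\in\mathrm{Hom}(\mu_n,G)$ defines an action of $\mu_n$ on $Z$, with fixed scheme $Z^\rho$, and
\begin{equation}
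I[Z/G]=\coprod_\rho\,[Z^\rho/G].
\end{equation}
The map $Z^\rho\to[Z^\rho/G]$ is \'etale of degree $n^m$. So $Z^\rho$ is flat over $S$, and the second term of \eqref{defect} is the average over $\rho$ of the corresponding terms for $Z$.

The cohomology of $[Z/G]$ is the part of weight zero in the cohomology of $Z$, and the orbifold forms are the invariant forms. By the orthogonality of characters, $\hchi([Z/G],\ov E)$ is the average of the numbers $\hchi_{\rho(\zeta)}(Z,\ov E)$, except that the $L^2$-metrics differ by the factor $n^m$. This factor contributes a rational multiple of $\log n$, which lies in $\Lambda_N$. So $\delta([Z/G],E)$ is the average of the defects $\delta_{\rho(\zeta)}(Z,E)$, and these vanish by Theorem \ref{KRthm}.
\end{proof}

Let $G=\mu_n^m$ act on $(\pp^1)^m$, the $l$-th copy of $\mu_n$ rotating the $l$-th factor. Then
\begin{equation}
\Q=[(\pp^1)^m/G]
\end{equation}
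is a smooth arithmetic orbifold over $S$. It will stand in for $BG$, whose generic stabilizer is not trivial. We write $\chi$ for the Euler characteristic over $\cc$.

\begin{proposition}\label{dprod}
For vector bundles $E$ on $\X$ and $F$ on $\Q$,
\begin{equation}
\delta(\X\times_S\Q,E\boxtimes F)=\chi(\Q,F)\,\delta(\X,E).
\end{equation}
\end{proposition}
\begin{proof}
We use product metrics. By the K\"unneth formula and the product formula for the torsion \cite{RS}, whose proof applies to orbifolds without change,
\begin{equation}\label{kun}
\hchi(\X\times\Q,\ov E\boxtimes\ov F)=\chi(\Q,F)\,\hchi(\X,\ov E)+\chi(\X,E)\,\hchi(\Q,\ov F).
\end{equation}
We have $I(\X\times\Q)=I\X\times I\Q$, and each component of $I\Q$ has a finite \'etale cover by a power of $\pp^1$. Let $x\in\hC(I\X)$ and $y\in\hC(I\Q)$. Pushing forward along these powers of $\pp^1$, we get
\begin{equation}\label{kun2}
\hdeg_{I\X\times I\Q}(x\boxtimes y)=\hdeg_{I\X}(x)\int_{I\Q(\cc)}\cv(y)+\hdeg_{I\Q}(y)\int_{IX}\cv(x).
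\end{equation}
Take $x=\htd{}^A_g(\X)\hch_g(\ov E)$ and $y=\htd{}^A_g(\Q)\hch_g(\ov F)$. By Kawasaki's formula \cite{Kawasaki}, the two integrals are $\chi(\Q,F)$ and $\chi(\X,E)$. Subtracting \eqref{kun2} from \eqref{kun}, we find that the defect of the product is $\chi(\Q,F)\delta(\X,E)+\chi(\X,E)\delta(\Q,F)$. The last term vanishes by Proposition \ref{dquot}.
\end{proof}

\subsection{Cyclic covers}\label{s42}
\begin{proposition}\label{dcyc}
Let $\Y$ be an arithmetic orbifold, let $M$ be a line bundle on $\Y$, and let $s$ be a section of $M^n$. Suppose that $\Y'=\{z\in M:z^n=s\}$ is an arithmetic orbifold. For every vector bundle $E$ on $\Y$,
\begin{equation}
\delta(\Y',E)=\sum_{j=0}^{n-1}\delta(\Y,E\otimes M^{-j}).
\end{equation}
\end{proposition}
\begin{proof}
On $\PP=\pp(M\oplus\OO)$, let $z$ and $w$ be the tautological sections of $\pi^*M(1)$ and $\OO(1)$. Then $\Y'$ is the zero locus of the section $z^n-sw^n$ of $\pi^*M^n(n)$, and $w$ trivializes $\OO(1)$ on $\Y'$. By Proposition \ref{ddiv}, applied to $\pi^*E(n)$,
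\begin{equation}
\delta(\Y',E)=\delta(\PP,\pi^*E(n))-\delta(\PP,\pi^*(E\otimes M^{-n})).
\end{equation}
By \eqref{add} and \eqref{dproj}, the first term on the right is $\sum_{j=0}^n\delta(\Y,E\otimes M^{-j})$, and the second one is $\delta(\Y,E\otimes M^{-n})$.
\end{proof}

\subsection{An intermediate result}\label{s43}
The next statement is an arithmetic variant of the covering constructions of Kawamata \cite{Kawamata} and of Kresch and Vistoli \cite{KV}. The integer $n$ is that of Section \ref{s13}.

\begin{theorem}\label{branch}
Let $\X$ be an arithmetic orbifold whose stabilizers act faithfully on a sum of line bundles, and let $p\nmid N$ be a prime. There is a multiple $N'$ of $N$, prime to $p$, such that over $S'=\Spec\zz[1/N']$ there are line bundles $M_1,\dots,M_m$ on $\X$ and sections $s_l$ of $M_l^n$ with the following properties.

a) For $J\subset\{1,\dots,m\}$, the common zero locus $D_J$ of the $s_l$, $l\in J$, is empty or regular of codimension $|J|$. Moreover $I\X\times_\X D_J$ is flat over $S'$.

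b) The stabilizer of each geometric point $x$ acts faithfully on the sum of the fibers $M_{l,x}$ for which $s_l(x)\neq0$.
\end{theorem}
\begin{proof}
The proof is given in Section \ref{s5}.
\end{proof}

\subsection{The vanishing of the defect}\label{s44}
\quad

\textbf{1. Reduction to abelian stabilizers.} Let $V$ be the faithful bundle of Assumption (*). Its flag bundle is a tower of projective bundles over $\X$. By \eqref{dproj} with $k=0$, the pull-back of $E$ to the flag bundle has the same defect as $E$. A stabilizer of the flag bundle is a finite group of triangular matrices whose order is prime to the characteristic. It contains no unipotent element other than $1$, so it acts faithfully on the sum of the tautological line bundles. We may therefore assume that $\X$ satisfies the hypothesis of Theorem \ref{branch}.

\textbf{2. The tower.} Fix a prime $p\nmid N$, take the data of Theorem \ref{branch}, and work over $S'$. Let $G=\mu_n^m$, and let $\kappa_l$ be the line bundle on $\Q$ defined by the $l$-th coordinate character of $G$. Then $\kappa_l^n$ is canonically trivial. So $s_l$ is a section of $(M_l\boxtimes\kappa_l)^n$ on $\Y_0=\X\times\Q$. Define inductively
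\begin{equation}
\Y_l=\{z_l\in M_l\boxtimes\kappa_l:z_l^n=s_l\}\longrightarrow\Y_{l-1},\qquad1\leq l\leq m .
\end{equation}
These morphisms are representable, finite and flat.

We check that each $\Y_l$ is an arithmetic orbifold. Only the regularity and the flatness of the inertia stack need an argument. By a), the sections that vanish at a point are part of a regular system of parameters. Extracting the $n$-th root of such a section replaces the parameter $s_l$ by $z_l$, and extracting the root of a unit is \'etale. So $\Y_l$ is regular. Next, let $W\subset I\X$ and $W'\subset I\Q$ be components, and let $J$ be the set of $i\leq l$ for which $M_i\boxtimes\kappa_i$ has nonzero weight on $W\times W'$. The part of $I\Y_l$ above $W\times W'$ is defined by the equations $z_i=0$, $i\in J$. It is thus finite and flat over $(W\times_\X D_J)\times W'$, which is flat over $S'$ by a).

Let $Z\to\X$ be the cover obtained by extracting the roots of all the $s_l$ in the bundles $M_l$. An automorphism of a point of $Z$ fixes each nonzero root, so it is trivial by b). Hence $Z$ is an algebraic space. It is finite over the coarse space of $\X$, so it is a projective scheme. The bundles $\kappa_l$ become trivial on the $G$-torsor $\X\times(\pp^1)^m\to\Y_0$. Therefore
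\begin{equation}\label{top}
\Y_m=\big[\big(Z\times(\pp^1)^m\big)/G\big].
\end{equation}

\textbf{3. Descending the tower.} For $j\in\{0,\dots,n-1\}^m$, put $M^{-j}=\bigotimes_lM_l^{-j_l}$ and $\kappa^{-j}=\bigotimes_l\kappa_l^{-j_l}$. By \eqref{top} and Propositions \ref{dquot}, \ref{dcyc} and \ref{dprod}, in $\cc/\Lambda_{N'}$,
\begin{equation}\label{desc}
\begin{split}
0=\delta(\Y_m,E)&=\sum_j\delta\big(\X\times\Q,(E\otimes M^{-j})\boxtimes\kappa^{-j}\big)\\
&=\sum_j\chi(\Q,\kappa^{-j})\,\delta(\X,E\otimes M^{-j}).
\end{split}
\end{equation}
The cohomology of the structure sheaf of $(\pp^1)^m$ is the trivial representation of $G$ in degree $0$. So $\chi(\Q,\kappa^{-j})$ is $1$ for $j=0$, and $0$ for the other $j$. Thus \eqref{desc} says that the image of $\delta(\X,E)$ in $\cc/\Lambda_{N'}$ vanishes.

\textbf{4. Removing the auxiliary primes.} Let $d\in\cc$ represent $\delta(\X,E)\in\cc/\Lambda_N$. For each prime $p\nmid N$, we have shown that $d$ is a finite sum $\sum_{q\neq p}c_q\log q$ over primes $q$, with $c_q\in\qbar$. By Baker's theorem \cite[Theorem 2.1]{Baker}, the logarithms of the primes are linearly independent over $\qbar$. So the coefficients $c_q$ do not depend on $p$, and they vanish for all $q\nmid N$. Hence $d\in\Lambda_N$, which proves Theorem \ref{main}.\qed

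\subsection{A proof of Corollary \ref{cor}}\label{s45}
The components of $IX$ other than $X$ are points. They correspond to the conjugacy classes of the elements $g\neq1$ of the groups $G_x$, and such an element has no eigenvalue $1$ on $T_xX$. Their contribution to the integral in \eqref{maineq} is
\begin{equation}\label{pts}
\sum_x\frac1{|G_x|}\sum_{g\neq1}\frac{\Tr[g|_{E_x}]}{\det(1-g^{-1}|_{T_xX})}\sum_zR(z,0),
\end{equation}
where $z$ runs over the eigenvalues of $g$ on $T_xX$. For $z^n=1$, we have $L(z,s)=n^{-s}\sum_{k=1}^nz^k\zeta_H(s,k/n)$, where $\zeta_H$ is the Hurwitz zeta function. The numbers $\zeta_H(0,k/n)$ are rational, and $\zeta_H'(0,y)=\log\Gamma(y)-\frac12\log2\pi$ by Lerch's formula. By \eqref{Rdef},
\begin{equation}\label{R0}
R(z,0)\equiv\sum_{k=1}^{n-1}(z^k-z^{-k})\log\Gamma\Big(\frac kn\Big)\mod\qbar\log n .
\end{equation}
Corollary \ref{cor} follows from \eqref{pts} and \eqref{R0}.\qed

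\section{Construction of the branch divisors}\label{s5}
It remains to prove Theorem \ref{branch}. In Section \ref{s51}, we choose the sections on the fiber over $p$. In Section \ref{s52}, we check their properties near that fiber. Let $L_1,\dots,L_r$ be line bundles whose sum is faithful, and let $f:\X\to\ov\X$ be the map to the coarse space.

\subsection{The fiber over $p$}\label{s51}
The stabilizers act trivially on $L_i^n$, and their orders are invertible. So $L_i^n$ is the pull-back of a line bundle on $\ov\X$ \cite[Theorem 10.3]{Alper}. Twisting $L_i$ by a line bundle from $\ov\X$ does not change the action of the stabilizers. We may thus assume that
\begin{equation}
L_i^n=f^*H_i,\qquad H_i\text{ very ample on }\ov\X .
\end{equation}
If $d\equiv1\pmod n$, the stabilizers act on $L_i^d$ as they do on $L_i$, and a section of $H_i^d$ gives a section of $(L_i^d)^n$.

Let $e$ be the dimension of the fiber $\X_p$. A reduced Deligne--Mumford stack of finite type over $\mathbb F_p$ has a dense open substack which is smooth and is a gerbe over its coarse space. So we can partition $\X_p$ into finitely many connected smooth locally closed substacks $\Sigma_\alpha$ of this kind. Since taking invariants under the stabilizers is exact, the coarse space $\ov\Sigma_\alpha$ of $\Sigma_\alpha$ is a locally closed subscheme of $\ov\X$. The maps $\Sigma_\alpha\to\ov\Sigma_\alpha$ and $I\X\times_\X\Sigma_\alpha\to\Sigma_\alpha$ are \'etale.

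We use the following form of Poonen's Bertini theorem \cite[Theorems 1.1 and 1.3]{Poonen}. Given finitely many disjoint smooth subschemes of a projective space over $\mathbb F_p$, for every large $d$ there is a hypersurface of degree $d$ transverse to all of them. In particular, it avoids those of dimension zero.

Put $m=r(e+1)$, and choose a map $l\mapsto i(l)$ from $\{1,\dots,m\}$ to $\{1,\dots,r\}$ which takes each value $e+1$ times. We choose successively integers $d_l\equiv1\pmod n$ and sections $s_l$ of $H_{i(l)}^{d_l}$ with the following property.

\smallskip
(T) At each point of each $\ov\Sigma_\alpha$, the sections that vanish there have linearly independent differentials along $\ov\Sigma_\alpha$.
\smallskip

Suppose that (T) holds for $s_1,\dots,s_{l-1}$. Partition each $\ov\Sigma_\alpha$ according to which of these sections vanish. By (T), the pieces are smooth. We apply Poonen's theorem to these pieces, in the embedding given by $H_{i(l)}$, and we lift the coefficients of the hypersurface to $\zz$. This defines $s_l$, and (T) holds for $s_1,\dots,s_l$. Finally set $M_l=L_{i(l)}^{d_l}$.

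\subsection{A proof of Theorem \ref{branch}}\label{s52}
Let $x$ be a closed point over $p$ of an \'etale chart of $\X$, with maximal ideal $\mathfrak m_x$. The cotangent space of the stratum through $x$ is a quotient of $\mathfrak m_x/\mathfrak m_x^2$. By (T), the sections that vanish at $x$ are linearly independent in $\mathfrak m_x/\mathfrak m_x^2$. So $D_J$ is regular of codimension $|J|$ along $\X_p$.

Let $W$ be a component of $I\X$. It is regular and flat over $S$, so $\dim W_p=\dim W-1$. The fiber $W_p$ is partitioned into pieces which are \'etale over the strata. By (T),
\begin{equation}
\dim(W_p\times_\X D_J)\leq\dim W-1-|J| .
\end{equation}
So the $s_l$, $l\in J$, followed by $p$, form a regular sequence at each closed point of $W_p\times_\X D_J$. Hence $W\times_\X D_J$ is flat over $S$ along its fiber over $p$.

By (T), at most $e$ of the sections vanish at any point of $\X_p$. So for each $i$, the $e+1$ sections $s_l$ with $i(l)=i$ have no common zero on $\X_p$.

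We have thus checked three open conditions along the fiber over $p$. The locus where one of them fails is closed in a stack proper over $S$, and it does not meet that fiber. Its image in $S$ is therefore a finite set of primes different from $p$. Let $N'$ be the product of $N$ and of these primes. Then a) holds over $S'$. At a geometric point $x$ over $S'$, for each $i$ there is an $l$ with $i(l)=i$ and $s_l(x)\neq0$, and the stabilizer acts on $M_{l,x}$ as it does on $L_{i,x}$. Since $\bigoplus_iL_i$ is faithful, b) holds as well.\qed

\end{document}
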